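\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{introtheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\PP}{\mathbb P}\newcommand{\CC}{\mathbb C}\newcommand{\QQ}{\mathbb Q}\newcommand{\ZZ}{\mathbb Z}
\newcommand{\OO}{\mathcal O}\newcommand{\cU}{\mathcal U}\newcommand{\cN}{\mathcal N}
\newcommand{\bw}[1]{{\textstyle\bigwedge^{#1}}}
\newcommand{\freeprod}{\mathop{\ast}}
\DeclareMathOperator{\Bir}{Bir}\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\ord}{ord}

\title{Del Pezzo fibrations on Gushel--Mukai threefolds and the genus of solid threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every smooth Gushel--Mukai threefold is birational to a del Pezzo fibration of degree $2$. We deduce that every threefold with $h^0(-K)\geq 7$ is birational to a conic bundle or a del Pezzo fibration, and this bound is sharp. We also show that the group of birational transformations of any del Pezzo fibration of degree $2$ is not simple and is not generated by maps of bounded degree. This answers the degree $2$ case of a question of Blanc and Yasinsky, and disproves a statement announced by Khashin in 1986.
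\end{abstract}

\maketitle

\section{Introduction}

\subsection{The Fano threefold of degree $10$}
We work over $\CC$. A uniruled threefold is \emph{solid} if it is birational neither to a conic bundle nor to a del Pezzo fibration. The distinction matters for birational groups. The quotients built in \cite{BLZ,BY} come from fibrations. Those of Zikas \cite{Zik} come from involutions of sextic double solids, and he asks how far his construction extends to other Fano threefolds.

For the general member of every family of smooth Fano threefolds but one, solidity is decided by classical results. The exception is the family of \emph{Gushel--Mukai} (GM) threefolds, which have Picard rank $1$, index $1$ and degree $10$. They are not birationally rigid, since the links centred at lines and conics lead to a two-dimensional family of other GM threefolds \cite{DIM,DK}. Tyurin conjectured that the general one is birational to a quartic double solid, and this was disproved in \cite{DIM}. To our knowledge, no Mori fibre space over a positive-dimensional base was known to be birational to a general GM threefold.

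\begin{introtheorem}\label{T1}
Every smooth Gushel--Mukai threefold is birational to a Mori fibre space over $\PP^1$ whose generic fibre is a del Pezzo surface of degree $2$.
\end{introtheorem}

Had it been solid, the general GM threefold would have been a solid variety with infinitely many Fano models. The existence of such a variety is asked in \cite[\S 9]{DGO}.

The fibration is found after changing the model. We show that the birational class contains a GM threefold with a special point $p$, at which an elliptic quartic degenerates to four concurrent lines. Projection from these lines gives a sextic double solid, as in \cite{DK}. The point $p$ forces the sextic to have a double line, and the planes through that line give the fibration. The pencils of trivectors that produce $p$ were studied for general Lagrangians by Kapustka, Kapustka and Mongardi \cite[\S 4]{KKM}, in connection with elliptic curves on double EPW sextics. We give a direct proof that they exist for every Lagrangian.

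\subsection{Solid threefolds}
Theorem \ref{T1} is the missing case of a general statement.

\begin{introtheorem}\label{T2}
Let $X$ be a normal projective threefold with $h^0(X,-K_X)\geq 7$. Then $X$ is birational to a conic bundle or to a del Pezzo fibration.
\end{introtheorem}

Thus solid Fano threefolds have genus $h^0(-K)-2\le 4$. The bound is sharp, because a general intersection of a quadric and a cubic in $\PP^5$ is birationally rigid \cite{IPu}. It also follows that a general member of a family of smooth Fano threefolds is solid if and only if it is birationally rigid. Solidity has been decided for several families of weighted hypersurfaces and complete intersections; see \cite{Oka,DGO}. Our reduction to Theorem \ref{T1} uses Alexeev's method \cite{Ale}, which Prokhorov \cite{Pro} applied to the analogous problem for conic bundles alone.

\subsection{Groups of birational transformations}
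Blanc and Yasinsky proved that $\Bir(X)$ is not simple when $X$ is a del Pezzo fibration of degree $3$. They left degrees $2$ and $1$ open \cite[\S 1.4]{BY}. In degree $1$ the group is often finite \cite{Puk}. We settle degree $2$.

\begin{introtheorem}\label{T3}
Let $X\to B$ be a three-dimensional Mori fibre space over a curve, whose generic fibre is a del Pezzo surface of degree $2$.
\begin{enumerate}
\item There are an uncountable set $I$ and a homomorphism $\psi\colon\Bir(X)\to\freeprod_I\ZZ/2\ZZ$ admitting a section with values in $\Bir(X/B)$. In particular, $\Bir(X)$ is not simple.
\item $\Bir(X)$ is not generated by elements of bounded degree.
\end{enumerate}
\end{introtheorem}

Khashin described five kinds of birational maps between GM threefolds, centred at points, lines, conics, twisted cubics and elliptic quartics. He stated without proof that every birational map between GM threefolds is a composition of these; see \cite[\S 1]{DIM}. We show that this fails for every smooth GM threefold (Corollary \ref{khashin}).

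The homomorphism is built by the method of \cite{BLZ,BY}; see also \cite[\S 6]{BSY}. In \cite{BY} a link is measured by the genus of its centre, which is constant in degree $2$. We use instead the transcendence degree of its field of definition.

\section{Preliminaries}

\subsection{Rank $r$ fibrations and elementary relations}\label{s:sark}
Mori fibre spaces are projective, terminal and $\QQ$-factorial. We refer to \cite[Definition 3.1]{BLZ} for rank $r$ fibrations. A fibration $W\to B$ \emph{dominates} $Y\to B'$ if there are a birational contraction $W\dashrightarrow Y$ and a compatible morphism $B'\to B$ with connected fibres. We use the following facts.
\begin{itemize}
\item[(S1)] Each Sarkisov link arises from a rank $2$ fibration, unique up to pseudo-isomorphism over its base. The links dominated by a rank $3$ fibration form a cycle, called an \emph{elementary relation} \cite[\S\S 3--4]{BLZ}.
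\item[(S2)] The groupoid of birational maps between Mori fibre spaces is generated by links and isomorphisms \cite{Cor,HM}. Its relations are generated by the elementary ones, together with the trivial ones that come from inverting a link or composing it with isomorphisms \cite[Theorem 4.28]{BLZ}, \cite[\S 2.1]{Zik}.
\item[(S3)] A general fibre of a rank $r$ fibration is pseudo-isomorphic to a terminal weak Fano variety. If it is a surface, it is a del Pezzo surface \cite[Corollary 3.6]{BLZ}.
\item[(S4)] If $X\to B$ is a del Pezzo fibration of degree at most $3$, every element of $\Bir(X/B)$ is a composition of links of type II over $B$ \cite[\S 4]{BY}.
\end{itemize}

\subsection{Gushel--Mukai threefolds and Lagrangians}\label{s:GM}
Let $V_6$ be a vector space of dimension $6$. The wedge product is a symplectic form on $\bw3V_6$. Let $A\subset\bw3V_6$ be a Lagrangian subspace containing no nonzero decomposable vector. For every hyperplane $V_5\subset V_6$ we have $\dim(A\cap\bw3V_5)\le3$ \cite[Theorem B.2]{DK}.

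Suppose that this dimension is $2$ or $3$, and fix $v_0\in V_6\setminus V_5$. Set
\[
W_0=\{w\in\bw2V_5 \mid v_0\wedge w+\eta\in A\text{ for some }\eta\in\bw3V_5\},
\]
and, for such $w$ and $\eta$ and any $w'\in W_0$, set
\[
q_0(w,w')=-\eta\wedge w'\in\bw5V_5\cong\CC .
\]
Since $A$ is isotropic, $\xi\wedge w'=0$ for all $\xi\in A\cap\bw3V_5$ and $w'\in W_0$, and $q_0$ is a well-defined symmetric form. Define $X(A,V_5)\subset\PP(W)=\PP^7$ as follows.
\begin{itemize}
\item If the dimension is $2$, then $W=W_0$ and the equations are $w\wedge w=0$ and $q_0(w,w)=0$.
\item If the dimension is $3$, then $W=\CC\oplus W_0$ and the equations in $(z,w)$ are $w\wedge w=0$ and $z^2=q_0(w,w)$.
\end{itemize}

\begin{theorem}[{\cite[\S 3 and Corollary 4.16]{DK}; see also \cite{Deb}}]\label{DK}
Each $X(A,V_5)$ is a smooth GM threefold, and every smooth GM threefold arises in this way. Two GM threefolds with the same Lagrangian $A$ are birational.
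\end{theorem}

For $X=X(A,V_5)$, the hyperplane class $H=-K_X$ generates $\Pic(X)$, and $H^3=10$. The point $[w]$ defines a morphism $X\to\mathrm{Gr}(2,V_5)$. We write $\cU\subset V_5\otimes\OO_X$ for the pullback of the tautological bundle, so that $c_1(\cU^\vee)=H$.

\section{The construction}

For a flag $U\subset V_4\subset V_6$ with $\dim U=2$ and $\dim V_4=4$, consider the $6$-dimensional isotropic subspace
\[
R(U,V_4)=\bw2U\wedge V_6+\bw3V_4\subset\bw3V_6 .
\]

\begin{proposition}\label{pencil}
For every Lagrangian $A\subset\bw3V_6$ there is a flag $U\subset V_4$ such that $\dim(A\cap R(U,V_4))\ge2$.
\end{proposition}

\begin{proof}
Let $\mathcal I$ be the variety of tuples $(U,V_4,P,A)$, where $P\subset R(U,V_4)$ has dimension $2$ and $A\supset P$ is Lagrangian. It is projective and irreducible, of dimension $12+8+36=56$. The Lagrangian Grassmannian has dimension $55$. Hence $\mathcal I$ surjects onto it as soon as one fibre has a tangent space of dimension at most $1$ at one point. We exhibit such a point.

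Write $V_6=U\oplus M\oplus N$, with bases $u_1,u_2$; $m_1,m_2$; $n_1,n_2$, and put $V_4=U\oplus M$. Give the three summands the weights $1,0,-1$. Then $\bw3V_6=\bigoplus_{i=-2}^2\Omega_i$, where $\Omega_i$ is dual to $\Omega_{-i}$. We have $R:=R(U,V_4)=\Omega_2\oplus\Omega_1$, and $\Omega_0=U\wedge M\wedge N$. Let $P\subset\Omega_1$ be spanned by
\[
\xi_i=u_1\wedge u_2\wedge n_i+u_i\wedge m_1\wedge m_2,\qquad i=1,2.
\]
Put $\varepsilon_1=1$ and $\varepsilon_2=-1$. Let $A_0\subset\Omega_0$ consist of the vectors $\sum c_{ijk}\,u_i\wedge m_j\wedge n_k$ with
\[
c_{2j2}=\varepsilon_jc_{1j1},\qquad c_{2j1}=2\varepsilon_jc_{1j2}\qquad(j=1,2).
\]
The form on $\Omega_0$ is, up to sign, the tensor product of the area forms of $U$, $M$ and $N$. It follows that $A_0$ is Lagrangian in $\Omega_0$. Thus
\[
A=P\oplus A_0\oplus(P^\perp\cap\Omega_{-1})\oplus\Omega_{-2}
\]
is Lagrangian, and $A\cap R=P$.

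A tangent vector to the flag variety is an element
\[
D=(\alpha,\beta,\gamma)\in\Hom(U,M)\oplus\Hom(M,N)\oplus\Hom(U,N),
\]
which acts on $\bw3V_6$ as a derivation. Since $A\cap R=P$, the tangent space to the fibre of $\mathcal I$ over $A$ injects into $\{D\mid DP\subset A+R\}$. We examine the two graded parts of this condition.

\emph{Weight $0$.} The weight $0$ part of $D\xi_i$ is $a\wedge n_i+u_i\wedge b$, where
\[
a=\alpha(u_1\wedge u_2)=\sum a_{ij}\,u_i\wedge m_j,\qquad b=\beta(m_1\wedge m_2)=\sum b_{jk}\,m_j\wedge n_k .
\]
It lies in $A_0$ for both $i=1$ and $i=2$ exactly when, for $j=1,2$,
\[
a_{1j}+b_{j1}=0,\quad a_{2j}=2\varepsilon_jb_{j2},\quad a_{2j}+b_{j2}=0,\quad b_{j1}=2\varepsilon_ja_{1j}.
\]
As $1+2\varepsilon_j\ne0$, this gives $a=b=0$, and so $\alpha=\beta=0$.

\emph{Weight $-1$.} Here the condition is the vanishing, for all $i,j$, of
\[
\gamma\xi_i\wedge\xi_j=(\gamma u_i\wedge n_j+\gamma u_j\wedge n_i)\wedge u_1\wedge u_2\wedge m_1\wedge m_2 .
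\]
This says that the $2\times2$ matrix $(\gamma u_i\wedge n_j)$ is skew-symmetric. The solutions $\gamma$ form a space of dimension $1$.
\end{proof}

\begin{proposition}\label{cone}
Let $A$ be a Lagrangian with no decomposable vectors. There are subspaces $U\subset V_4\subset V_5$ such that $X=X(A,V_5)$ is defined and has the following property. Let $s\in H^0(X,\cU^\vee)$ be given by an equation of $V_4$ in $V_5$, and let $C$ be its zero scheme. Then $C$ is a curve, and it is the intersection of two quadric cones in a $3$-space $\Pi\subset\PP^7$. These cones have a common vertex $p$, and $\cU_p=U$.
\end{proposition}

\begin{proof}
Take $U\subset V_4$ and a $2$-dimensional subspace $P\subset A\cap R(U,V_4)$ from Proposition \ref{pencil}. Let $w$ span $\bw2U$. Every element of $P$ has the form $v\wedge w+\eta$ with $\eta\in\bw3V_4$. All vectors of $\bw3V_4$ are decomposable, so $v\wedge w+\eta\mapsto v \bmod V_4$ is an isomorphism $P\to V_6/V_4$.

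We first find $V_5$. The hyperplanes $V_5\supset V_4$ are parametrized by $\PP^1=\PP(V_6/V_4)$. The Lagrangians $\bw3V_5$ form a bundle $\mathcal L$ on $\PP^1$. It is an extension of $\bw2V_4\otimes\OO(-1)$ by $\bw3V_4\otimes\OO$, so $\deg\mathcal L=-6$. The lines $P\cap\bw3V_5$ form a subbundle $\mathcal K\cong\OO(-1)$. If $A\cap\bw3V_5$ had dimension $1$ for every $V_5\supset V_4$, the symplectic form would give an exact sequence
\[
0\to\mathcal K\to\mathcal L\to A^\vee\otimes\OO\to\mathcal K^\vee\to0 .
\]
This would imply $\deg\mathcal L=2\deg\mathcal K=-2$, which is false. So we may choose $V_5\supset V_4$ with $\dim(A\cap\bw3V_5)\ge2$, and we put $X=X(A,V_5)$.

Let $\Pi\subset\PP(W)$ be the linear subspace where the $\bw2V_5$-component lies in $\bw2V_4$. It has dimension at least $3$, and $C=X\cap\Pi$ as schemes. On $\Pi$ the equations of $X$ reduce to two quadrics, namely the Pl\"ucker quadric of $\bw2V_4$ and the one involving $q_0$. So each component of $C$ has degree at most $4$. Since the degree of a surface in $X$ is divisible by $10$, we get $\dim C\le1$. Hence $\Pi\cong\PP^3$, and $C$ is a complete intersection curve.

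Choose $v_1\in V_5\setminus V_4$. For $i=0,1$, the space $P$ contains a vector $v_i\wedge w+\eta_i$ with $\eta_i\in\bw3V_4$. Let $w'\in W_0\cap\bw2V_4$, so that $\eta_i\wedge w'=0$.
\begin{itemize}
\item The vector with $i=0$ shows that $w\in W_0$ and $q_0(w,w')=0$.
\item The vector with $i=1$ lies in $A\cap\bw3V_5$. Hence $v_1\wedge w\wedge w'=0$, that is, $w\wedge w'=0$.
\end{itemize}
Thus both quadrics are singular at the point $p=[w]$ of $\Pi$.
\end{proof}

We keep this notation, and we write $L=\PP(U)\subset\PP(V_4)=\PP^3$. Call a prime divisor over $\PP^3$ \emph{vertical} if its centre lies in a plane containing $L$ but does not lie in $L$.

\begin{proposition}\label{model}
There are a smooth projective threefold $Y$, a birational morphism $Y\to X$ and a generically finite morphism $\rho\colon Y\to\PP^3$ of degree $2$ such that:
\begin{enumerate}
\item $-K_Y=\rho^*\OO(1)$;
\item one exceptional divisor $G$ of $Y\to X$ satisfies $\rho(G)=L$;
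\item all the other exceptional divisors of $Y\to X$ are vertical.
\end{enumerate}
\end{proposition}

\begin{proof}
The curve $C$ is the cone over a length $4$ scheme $\Theta=\{q=q'=0\}\subset\PP^2$, where $q,q'$ are conics. This scheme is curvilinear. Indeed, suppose it is not. Then $C$ has three-dimensional tangent spaces along one of its lines $\ell$, so $T_xX=T_x\Pi$ for all $x\in\ell$. Hence $N_{\ell/X}\cong N_{\ell/\Pi}$ has degree $2$, whereas adjunction gives degree $-1$.

We have $T_pC=T_pX$. So $s$ vanishes to order $2$ at $p$, and the quadratic parts of its two components span $\langle q,q'\rangle$. Let $Y_1\to X$ be the blowup of $p$, with exceptional divisor $G$. Then $s$ induces a section $s_1$ of $\cU^\vee(-2G)$, whose zero scheme $C_1$ meets $G$ in $\Theta$. Being a local complete intersection curve with no component in $G$, the scheme $C_1$ is the blowup of $C$ at $p$. It is therefore a $\PP^1$-bundle over $\Theta$. Along each of its disjoint lines $\ell$ we can choose local analytic coordinates $x,y,z$ and a trivialization in which $s_1=(z,y^m)$, where $m$ is the multiplicity of $\ell$.

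Let $\PP(\cU)\to Y_1$ be the bundle of lines in $\cU$, and let $\zeta$ be the pullback of $\OO(1)$ from $\PP(V_5)$. The blowup of $Y_1$ along $C_1$ is
\[
Y_2=\{(x,[v])\in\PP(\cU)\mid\langle s_1(x),v\rangle=0\}\in|\zeta-2G| .
\]
It maps to $\PP(V_4)$ by $(x,[v])\mapsto[v]$. We have $K_{\PP(\cU)}=2G-2\zeta$, so $K_{Y_2}=-\zeta$. Also $\zeta^3\cdot G=0$, and so
\[
\zeta^3\cdot Y_2=\zeta^4=H^3-2H\cdot c_2(\cU^\vee)=10-2\deg C=2 .
\]
Locally, $Y_2$ is smooth or has the equation $tz+y^m=0$. Thus its only singularities are curves $\sigma_\ell$ of transversal type $A_{m-1}$, one over each line $\ell$ with $m\geq2$. Let $Y\to Y_2$ be the crepant resolution obtained by repeatedly blowing up these curves. This gives $\rho$ and proves (1).

The strict transform of $G$ maps to $\PP(\cU_p)=L$ by the pencil $\langle q,q'\rangle$. This proves (2).

Every other exceptional divisor has centre $\PP(\cU|_\ell)$ or $\sigma_\ell$ on $Y_2$. The image of $\ell$ in $\mathrm{Gr}(2,V_4)$ is a line through $[U]$. It parametrizes the planes lying between subspaces $V_1$ and $V_3$, where $V_1\subset U\subset V_3\subset V_4$. So $\PP(\cU|_\ell)$ maps onto the plane $\PP(V_3)\supset L$, and it is vertical.

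It remains to show that $\sigma_\ell$ does not map into $L$. For $m\ge2$, the differential
\[
ds_1\colon N_{\ell/Y_1}\to\cU^\vee(-2G)|_\ell
\]
has constant rank $1$. Its kernel is the normal bundle of $\ell$ in $C_1$, which is trivial. Since $\deg N_{\ell/Y_1}=-3$ and $G\cdot\ell=1$, its image defines a subbundle of $\cU^\vee|_\ell$ of degree $-1$. The curve $\sigma_\ell$ corresponds to the annihilator of this subbundle, which is a subbundle of $\cU|_\ell$ of degree $-2$. But $\cU_x\cap U=V_1$ for general $x\in\ell$. So the only section of $\PP(\cU|_\ell)$ that maps into $L$ corresponds to $V_1\otimes\OO_\ell$, which has degree $0$. This proves (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
By Theorem \ref{DK}, we may assume that $X$ is as in Proposition \ref{cone}. Let $Y\to Z\to\PP^3$ be the Stein factorization of $\rho$. By Proposition \ref{model}(1), the morphism $Y\to Z$ is crepant. So $Z$ has canonical singularities and is a double cover of $\PP^3$ branched along a reduced sextic $\Delta$.

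The divisor $G$ has discrepancy $0$ over $Z$, and its centre is a curve over $L$. Hence $Z$ is singular along that curve, and $\Delta$ is singular along $L$. As $(\PP^3,\frac12\Delta)$ is klt, the multiplicity of $\Delta$ along $L$ is $2$ or $3$.

Let $\pi\colon\widetilde\PP\to\PP^3$ be the blowup of $L$, with exceptional divisor $E$. The divisor $\pi^*\Delta-2E$ is reduced. The double cover $\widetilde Z\to\widetilde\PP$ branched along it is therefore normal. It is crepant over $Z$, so it has canonical singularities. Projection from $L$ gives a morphism $\widetilde Z\to\PP^1$. Its generic fibre is a double plane branched along a quartic, and has Du Val singularities.

Let $\widehat Y\to\widetilde Z$ be a $\QQ$-factorial terminalization. The generic fibre $S$ of $\widehat Y\to\PP^1$ is smooth, and $-K_S$ is nef with $K_S^2=2$. Both $\widehat Y$ and $Y$ are terminal crepant models of $Z$, so they are isomorphic in codimension $1$. Hence $\mathrm{Cl}(\widehat Y)$ is generated by $H$, $G$ and vertical divisors.

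The restriction $\mathrm{Cl}(\widehat Y)\to\Pic(S)$ is surjective and kills the vertical divisors. It also kills the class of a general fibre. The coefficient of $H$ in that class is positive, because the fibre maps to a divisor of $X$. Therefore $\Pic(S)$ has rank $1$, and $S$ is a del Pezzo surface of degree $2$. A minimal model program for $\widehat Y$ over $\PP^1$ does not change $S$, and it ends with the required Mori fibre space.
\end{proof}

\section{Consequences}

\subsection{The genus of solid threefolds}
A threefold that carries a pencil whose general member has a uniruled component is not solid. To see this, resolve the pencil, take the Stein factorization and run a relative minimal model program.

We write $a(E,X)$ for the discrepancy of a divisor $E$ over $X$. The next lemma follows the method of \cite{Ale}.

\begin{lemma}\label{mmp}
Let $X$ be a solid normal projective threefold, and let $\cN\subset|-K_X|$ be a linear system of positive dimension.
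\begin{enumerate}
\item $\cN$ has no fixed component. If $K_X$ is $\QQ$-Cartier, then $\ord_E\cN\le a(E,X)$ for every exceptional divisor $E$ over $X$.
\item There is a $\QQ$-factorial projective threefold $Z$, birational to $X$, on which the transform $\cN_Z$ lies in $|-K_Z|$ and the pair $(Z,\cN_Z)$ is terminal.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $f\colon Y\to X$ be a resolution on which the mobile part $\cN_Y$ of $\cN$ is free. Let $\Delta$ be one third of the sum of three general members of $\cN_Y$. The pair $(Y,\Delta)$ is terminal. Run a $(K_Y+\Delta)$-minimal model program. The components of $\Delta$ move, so none of them is contracted, and the output $(Z,\Delta_Z)$ is terminal. Hence so is $(Z,\cN_Z)$.

Suppose that the output is a fibration. Since $\Delta_Z$ is mobile, it is a Mori fibre space, and its base is a point because $X$ is solid. Then $-(K_Z+F)$ is ample for every component $F$ of a member of $\cN_Z$. By adjunction $F$ is uniruled, which contradicts solidity.

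So $Z$ is a minimal model. By log abundance \cite{KMM}, we have $K_Y+\cN_Y\sim_\QQ D$ for some $D\ge0$. If $\Phi$ is the fixed part of $\cN$, then $f_*D+\Phi\sim_\QQ0$. Thus $\Phi=0$ and $D$ is $f$-exceptional.

As $K_X+\cN\sim0$, we also have $K_Y+\cN_Y\sim D'$ for an integral $f$-exceptional divisor $D'$. Two $\QQ$-linearly equivalent exceptional divisors are equal, so $D'=D\ge0$. When $K_X$ is $\QQ$-Cartier, the coefficient of $E$ in $D'$ is $a(E,X)-\ord_E\cN$. This proves (1).

The image of $D$ on $Z$ is semiample of Iitaka dimension $0$, so it is zero. This proves (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Since $-K_X$ is linearly equivalent to a nonzero effective divisor, $X$ is uniruled. Suppose that it is solid, and apply Lemma \ref{mmp}(2) to $\cN=|-K_X|$. By \cite[Lemma 1.22]{Ale}, the base locus of the terminal pair $(Z,\cN_Z)$ is a finite set of smooth points. So $-K_Z$ is Cartier and nef.

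\emph{Step 1: $-K_Z$ is big.} Three general members of $\cN_Z$ meet in a finite set. If $(-K_Z)^3=0$, this set is empty, so $\cN_Z$ is free and maps $Z$ onto a curve or a surface. The hyperplanes containing the tangent space at a general point of the image give a subsystem of dimension at least $3$. In the curve case it has a fixed component. In the surface case it has multiplicity at least $2$ along a curve in the smooth locus of $Z$. Both cases contradict Lemma \ref{mmp}(1).

Hence the anticanonical model $V$ of $Z$ is a Fano threefold with canonical Gorenstein singularities, and $h^0(-K_V)\ge7$.

\emph{Step 2: $V$ is smooth.} Let $x\in V$ be a singular point. If $x$ is not compound Du Val, there is a divisor of discrepancy $0$ with centre $x$ \cite[Theorem 5.34]{KM}. The anticanonical divisors through $x$ then contradict Lemma \ref{mmp}(1).

So $x$ is a hypersurface singularity, and $\OO_V/\mathfrak m_x^2$ has length $5$. The sections of $-K_V$ that vanish modulo $\mathfrak m_x^2$ therefore form a system $\cN'$ of positive dimension. Let $E$ be an exceptional divisor of the normalized blowup of $x$. Adjunction on the blowup of $\CC^4$ gives $a(E,V)\le\ord_E\mathfrak m_x$. On the other hand, $\ord_E\cN'\ge2\ord_E\mathfrak m_x$. This again contradicts Lemma \ref{mmp}(1).

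\emph{Step 3: the smooth case.} A smooth Fano threefold of Picard rank at least $2$ is either a conic bundle or the blowup of a smooth Fano threefold along a curve \cite{MM}. Blowing down does not decrease $h^0(-K)$, so we may assume that $V$ has Picard rank $1$.

Suppose that $-K_V=rH$ with $r\ge2$. Then $h^0(H)\ge3$, so $|-K_V|$ has a positive-dimensional subsystem with a fixed component. This is excluded by Lemma \ref{mmp}(1). So $V$ has index $1$ and genus $g\geq5$. By \cite{IP}:
\begin{itemize}
\item for $g=5$ it is birational to a conic bundle;
\item for $g=8$ it is birational to a cubic threefold, and hence to a conic bundle;
\item for $g\in\{7,9,10,12\}$ it is rational.
\end{itemize}
The only remaining case is $g=6$, which is excluded by Theorem \ref{T1}.
\end{proof}

\begin{corollary}
A solid smooth Fano threefold has Picard rank $1$, index $1$ and degree $2$, $4$ or $6$. A solid terminal Fano threefold satisfies $(-K)^3\le14$.
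\end{corollary}

\begin{proof}
In the smooth case $h^0(-K)=\frac12(-K)^3+3$, so $(-K)^3\le6$. The three families with such a degree and Picard rank at least $2$ consist of del Pezzo fibrations \cite[Chapter 12]{IP}.

In the terminal case, Reid's formula \cite{Rei} reads
\[
h^0(-K)=\tfrac12(-K)^3+3-\sum\frac{b(r-b)}{2r},
\]
where the sum runs over the basket. We have $\sum(r-\frac1r)\le24$ by \cite{KMMT}, and $\frac{b(r-b)}{2r}\le\frac r8\le\frac16(r-\frac1r)$ for $r\geq 2$. So the sum is at most $4$, and $h^0(-K)\le6$ gives the bound.
\end{proof}

Conversely, all smooth members of the families of degree $2$ and $4$ are birationally rigid, and so is the general member in degree $6$ \cite{IPu}.

\subsection{Homomorphisms from del Pezzo fibrations of degree $2$}
Let $X\to B$ be as in Theorem \ref{T3}, with generic fibre $S$ over $K=\CC(B)$. For $Q\in S(K)$, let $S_Q$ be the blowup of $S$ at $Q$. When $S_Q$ is a del Pezzo surface, it has degree $1$, and its Bertini involution induces an element $\iota_Q\in\Bir(S)=\Bir(X/B)$.

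A \emph{pair} $(B',T)$ consists of a smooth projective curve $B'$ and a surface $T$ over $\CC(B')$. Isomorphisms of pairs may act nontrivially on the curve. A pair \emph{descends} to an algebraically closed field $k\subset\CC$ if it is isomorphic to the base change of a pair over $k$. Let $\delta(B',T)$ be the least transcendence degree of such a field over $\QQ$.

\begin{lemma}\label{bounded}
There is a constant $d_0$ with the following property. Let $Y\to B'$ be a three-dimensional rank $2$ fibration over a curve, with generic fibre $T$. If it is dominated by a rank $3$ fibration $W$ over a point, then $\delta(B',T)\le d_0$.
\end{lemma}

\begin{proof}
By (S3), $W$ is pseudo-isomorphic to a terminal weak Fano threefold. Its anticanonical model $V$ lies in a bounded family \cite{KMMT}. So $V$ is defined over an algebraically closed field $k$ whose transcendence degree is at most an absolute constant $d_0$.

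Let $W_0$ be a $\QQ$-factorial terminalization of $V$ over $k$. Then $W_0\otimes_k\CC$ is pseudo-isomorphic to $W$. All its divisor classes are defined over $k$, because $H^1(\OO_{W_0})=0$. Both $Y$ and $B'$ are the $\mathrm{Proj}$ of the section ring of such a class. Hence $Y\to B'$ descends to $k$.
\end{proof}

\begin{lemma}\label{unbounded}
Let $k\subset\CC$ be a countable algebraically closed field, and let $d\geq0$. There is $Q\in S(K)$ such that $S_Q$ is a del Pezzo surface and $(B,S_Q)$ descends to no algebraically closed extension of $k$ of transcendence degree at most $d$.
\end{lemma}

\begin{proof}
We may enlarge $k$ so that $X\to B$ is defined over it. Choose $n$ with $2n>d+3$, and distinct points $b_1,\dots,b_n\in B(k)$ with smooth del Pezzo fibres. Choose points $x_i\in X_{b_i}$ whose coordinates together generate a field of transcendence degree $2n$ over $k$. By \cite{GHS} and \cite[Theorem IV.6.10]{Kol}, there is a section $Q$ through all the $x_i$. Since $x_1$ is general in its fibre, $S_Q$ is a del Pezzo surface.

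Suppose that $(B,S_Q)$ descends to an extension $k'$ of $k$ of transcendence degree at most $d$. As $\dim\Aut(B)\le3$, we may enlarge $k'$ to have transcendence degree at most $d+3$ and assume that the identification of the base curves is defined over $k'$. Then $S_Q\cong T'\otimes_{K'}K$, where $T'$ is a del Pezzo surface over $K'=k'(B)$.

The field $K'$ is algebraically closed in $K$, so every $K$-point of a finite $K'$-scheme is a $K'$-point. We apply this twice. First, the $(-1)$-curve over $Q$ is defined over $K'$, and contracting it gives a pointed surface $(S',Q')$ over $K'$. Second, the isomorphism $S'\otimes K\cong S$ is defined over $K'$, since del Pezzo surfaces of degree $2$ have finite automorphism groups. Hence $Q\in S(K')$. So all the points $x_i=Q(b_i)$ are defined over $k'$, which contradicts $2n>d+3$.
\end{proof}

Let $I$ be the set of isomorphism classes of pairs $(B,S_Q)$ such that $S_Q$ is a del Pezzo surface and $\delta(B,S_Q)>d_0$. By Lemma \ref{unbounded}, the function $\delta$ is unbounded on $I$. The lemma also shows that $I$ is uncountable, because countably many pairs descend to a common countable field. We write $g_\tau$ for the generator of $\freeprod_I\ZZ/2\ZZ$ indexed by $\tau\in I$.

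\begin{proposition}\label{hom}
There is a homomorphism $\Psi$ from the groupoid of birational maps between Mori fibre spaces birational to $X$ to $\freeprod_I\ZZ/2\ZZ$, given on generators as follows. A link is sent to $g_\tau$ if its rank $2$ fibration is over a curve and has generic fibre in the class $\tau$. All other links, and all isomorphisms, are sent to $1$. Moreover, $\Psi(\iota_Q)=g_\tau$ whenever $(B,S_Q)$ has class $\tau\in I$.
\end{proposition}

\begin{proof}
The trivial relations are respected. By (S2), it suffices to consider an elementary relation that contains a link of some class $\tau\in I$. Let $B'$ be the base of this link, and let $T$ be its generic fibre. By Lemma \ref{bounded}, the rank $3$ fibration $W$ of the relation has base $B'$. Its generic fibre is a del Pezzo surface by (S3), and it admits a birational morphism to $T$. As $K_T^2=1$, it is $T$ itself.

The surface $T$ has Picard rank $2$, and the Bertini involution exchanges its two extremal rays. So both extremal contractions are birational, with targets of Picard rank $1$, and $T$ has no fibration over a curve. It follows that all Mori fibre spaces in the relation have base $B'$, and each of them selects one of the two contractions of $T$.

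A link in the relation with generic fibre $T$ changes this selection and has image $g_\tau$. Any other link in the relation has a generic fibre of Picard rank $1$, keeps the selection and has image $1$. The relation is a closed cycle, so its image is an even power of $g_\tau$. Thus $\Psi$ is well defined.

By \cite{Isk}, every link from the surface $S$ is an involution $\iota_Q$ followed by an isomorphism, and
\[
\Bir(S)=\Big(\freeprod_Q\langle\iota_Q\rangle\Big)\rtimes\Aut(S).
\]
So there is a homomorphism $\psi_S$ on $\Bir(S)$ that kills $\Aut(S)$, sends $\iota_Q$ to $g_\tau$ if $(B,S_Q)$ has class $\tau\in I$, and kills the other $\iota_Q$.

By (S4), an element of $\Bir(X/B)$ is a composition of links over $B$. On generic fibres, each of these links is either an isomorphism or some $\iota_Q$ followed by an isomorphism. In both cases $\Psi$ agrees with $\psi_S$. Hence $\Psi=\psi_S$ on $\Bir(X/B)$, which proves the last claim.
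\end{proof}

\begin{proposition}\label{generation}
For every $d$, some element of $\Bir(X)$ is not a composition of birational maps between Mori fibre spaces each of which is, up to isomorphism, defined over a field of transcendence degree at most $d$.
\end{proposition}

\begin{proof}
A map defined over an algebraically closed field $k\subset\CC$ has a Sarkisov decomposition over $k$. So $\Psi$ sends every such composition into the subgroup generated by the $g_\tau$ with $\delta(\tau)\le d$. This subgroup does not contain $\Psi(\iota_Q)$ when $\delta(B,S_Q)>\max(d,d_0)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Let $\psi$ be the restriction of $\Psi$ to $\Bir(X)$. For each $\tau\in I$, choose a point $Q_\tau$ representing it. Then $g_\tau\mapsto\iota_{Q_\tau}$ is a section of $\psi$, which proves (1).

Maps of bounded degree are parametrized by a scheme of finite type over a finitely generated field. They are therefore defined over fields of bounded transcendence degree, and (2) follows from Proposition \ref{generation}.
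\end{proof}

\begin{corollary}\label{khashin}
Let $X$ be a smooth GM threefold. Then $\Bir(X)$ surjects onto an uncountable free product of groups of order $2$, and the kernel contains every composition of Sarkisov links between Fano threefolds. Moreover, $X$ has birational self-maps that are not compositions of the maps centred at points, lines, conics, twisted cubics and elliptic quartics.
\end{corollary}

\begin{proof}
By Theorem \ref{T1}, the results above apply to $X$. A link between Fano threefolds has a point as its base, so $\Psi$ sends it to $1$. Each of the five kinds of maps is determined by a GM threefold and a centre, and these data form a bounded family. So Proposition \ref{generation} gives the last claim.
\end{proof}

\subsection{Remaining questions}
We have not classified all the Mori fibre spaces birational to a GM threefold, and we have not found generators of its birational group. By Corollary \ref{khashin}, any generating set must contain maps of unbounded degree.

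Cantat asked whether $\Bir(X)$ can be both infinite-dimensional and simple \cite[\S 1.2]{BY}. The methods of \cite{BLZ,BY} and Theorem \ref{T3} do not reach threefolds whose only Mori fibre space models are Fano varieties and del Pezzo fibrations of degree $1$. Theorem \ref{T2} shows that the solid ones among them have genus at most $4$ on every model.

\begin{thebibliography}{KMMT}
\bibitem[Ale]{Ale} V. Alexeev, \emph{General elephants of $\QQ$-Fano 3-folds}, Compositio Math. 91 (1994).
\bibitem[BLZ]{BLZ} J. Blanc, S. Lamy, S. Zimmermann, \emph{Quotients of higher-dimensional Cremona groups}, Acta Math. 226 (2021).
\bibitem[BSY]{BSY} J. Blanc, J. Schneider, E. Yasinsky, \emph{Birational maps of Severi--Brauer surfaces, with applications to Cremona groups of higher rank}, arXiv:2211.17123.
\bibitem[BY]{BY} J. Blanc, E. Yasinsky, \emph{Quotients of groups of birational transformations of cubic del Pezzo fibrations}, J. \'Ec. polytech. Math. 7 (2020).
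\bibitem[Cor]{Cor} A. Corti, \emph{Factoring birational maps of threefolds after Sarkisov}, J. Algebraic Geom. 4 (1995).
\bibitem[Deb]{Deb} O. Debarre, \emph{Gushel--Mukai varieties}, arXiv:2001.03485.
\bibitem[DIM]{DIM} O. Debarre, A. Iliev, L. Manivel, \emph{On the period map for prime Fano threefolds of degree 10}, J. Algebraic Geom. 21 (2012).
\bibitem[DK]{DK} O. Debarre, A. Kuznetsov, \emph{Gushel--Mukai varieties: classification and birationalities}, Algebr. Geom. 5 (2018).
\bibitem[DGO]{DGO} T. Duarte Guerreiro, T. Okada, \emph{A survey on birational rigidity of threefold weighted complete intersections}, arXiv:2508.13025.
\bibitem[GHS]{GHS} T. Graber, J. Harris, J. Starr, \emph{Families of rationally connected varieties}, J. Amer. Math. Soc. 16 (2003).
\bibitem[HM]{HM} C. Hacon, J. McKernan, \emph{The Sarkisov program}, J. Algebraic Geom. 22 (2013).
\bibitem[Isk]{Isk} V. Iskovskikh, \emph{Factorization of birational maps of rational surfaces from the viewpoint of Mori theory}, Russian Math. Surveys 51 (1996).
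\bibitem[IP]{IP} V. Iskovskikh, Yu. Prokhorov, \emph{Fano varieties}, Encyclopaedia Math. Sci. 47, Springer, 1999.
\bibitem[IPu]{IPu} V. Iskovskikh, A. Pukhlikov, \emph{Birational automorphisms of multidimensional algebraic manifolds}, J. Math. Sci. 82 (1996).
\bibitem[KKM]{KKM} G. Kapustka, M. Kapustka, G. Mongardi, \emph{EPW sextics vs EPW cubes}, arXiv:2202.00301.
\bibitem[KMM]{KMM} S. Keel, K. Matsuki, J. McKernan, \emph{Log abundance theorem for threefolds}, Duke Math. J. 75 (1994); correction, ibid. 122 (2004).
\bibitem[Kol]{Kol} J. Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.
\bibitem[KMMT]{KMMT} J. Koll\'ar, Y. Miyaoka, S. Mori, H. Takagi, \emph{Boundedness of canonical $\QQ$-Fano 3-folds}, Proc. Japan Acad. Ser. A 76 (2000).
\bibitem[KM]{KM} J. Koll\'ar, S. Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Univ. Press, 1998.
\bibitem[MM]{MM} S. Mori, S. Mukai, \emph{On Fano 3-folds with $B_2\ge2$}, Adv. Stud. Pure Math. 1 (1983).
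\bibitem[Oka]{Oka} T. Okada, \emph{Birationally solid Fano 3-fold hypersurfaces}, arXiv:2305.06183.
\bibitem[Pro]{Pro} Yu. Prokhorov, \emph{Conic bundle structures on $\QQ$-Fano threefolds}, arXiv:2111.01003.
\bibitem[Puk]{Puk} A. Pukhlikov, \emph{Birational automorphisms of algebraic threefolds with a pencil of del Pezzo surfaces}, Izv. Math. 62 (1998).
\bibitem[Rei]{Rei} M. Reid, \emph{Young person's guide to canonical singularities}, Proc. Sympos. Pure Math. 46 (1987).
\bibitem[Zik]{Zik} S. Zikas, \emph{Rigid birational involutions of $\PP^3$ and cubic threefolds}, arXiv preprint, 2021.
\end{thebibliography}

\end{document}
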